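\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ab}{{\alpha\bar\beta}}
\newcommand{\pf}[1]{\medskip\noindent{\sc #1.}\quad}
\newcommand{\eop}{\hfill$\#$\medskip}
\title{Uniform Curvature Decay and Long Time Existence of the Ricci Flow on Positively Curved K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove three results on complete K\"ahler manifolds with bounded nonnegative bisectional curvature. The first is a three circle inequality for functions whose complex Hessian is bounded below by minus the Ricci form. The second says that, if the universal cover has no compact factor, the average scalar curvature of a ball decays like a power of the radius, uniformly in the center. The third says that the K\"ahler-Ricci flow on such a manifold exists for all time, with a curvature bound that is polynomial in time. In particular, on a complete noncompact K\"ahler manifold with bounded positive bisectional curvature, the curvature never blows up in finite time. No hypothesis on volume, injectivity radius or curvature decay is needed.
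\end{abstract}

\section{Introduction}

Let $(M,g)$ be a connected complete K\"ahler manifold of complex dimension $n$ with bounded nonnegative holomorphic bisectional curvature. By the work of Shi \cite{Shi89,Shi97}, the K\"ahler-Ricci flow
\begin{equation}\label{flow}
\frac{\partial}{\partial t}g_\ab(x,t)=-R_\ab(x,t),\qquad g(\cdot,0)=g,
\end{equation}
has a maximal solution on a time interval $[0,T_{\max})$. Its metrics are complete and have nonnegative bisectional curvature. The curvature is bounded on $M\times[0,T]$ for each $T<T_{\max}$, and it is unbounded on $M\times[0,T_{\max})$ if $T_{\max}$ is finite. We study the long time existence problem: {\it is $T_{\max}=+\infty$ whenever $M$ is noncompact and positively curved?} The problem arises at the first step of Shi's approach to the uniformization conjecture of Yau.

Write $R$ for the scalar curvature of the initial metric and
$$
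k(x,r)=\frac1{\Vol(B(x,r))}\int_{B(x,r)}R\,dV .
$$
Shi \cite{Shi97} obtained $T_{\max}=+\infty$ under the assumption that $k(x,r)\le C(1+r)^{-\theta}$ for some $\theta>0$, with $C$ independent of $x$. Ni and Tam \cite{NT04} weakened this to $k(x,r)\to0$ uniformly in $x$. For manifolds of maximal volume growth, long time existence was proved by Chen, Tang and Zhu \cite{CTZ} for surfaces, by Chen and Zhu \cite{CZ} for nonnegative curvature operator, and by Ni \cite{Ni05} in general. Chau, Li and Tam \cite{CLT} settled the case of $U(n)$-invariant metrics on $\mathbb C^n$. Under the stronger condition of nonnegative complex sectional curvature, Chan and Lee \cite{CL} recently obtained immortal flows from a decay assumption at one point. To our knowledge the general problem has remained open.

Yau's conjecture itself is proved in the recent preprint \cite{OA}; see \cite{DPS} for surfaces of positive sectional curvature. We do not use these results. The complex structure alone does not determine whether $T_{\max}$ is finite, since $\mathbb C^n$ carries complete K\"ahler metrics of bounded curvature for which it is \cite{LZ}.

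Our starting point is an idea of Chen and Zhu \cite{CZ}: the average scalar curvature is governed by the growth of functions whose complex Hessian dominates the Ricci form. Using a Busemann function as a weight, they produced such a function with linear growth, and concluded that
\begin{equation}\label{CZdecay}
k(x_0,r)\le \frac{C(x_0)}{1+r}
\end{equation}
on every complete noncompact K\"ahler manifold of positive bisectional curvature. Their argument gives no uniform control of $C(x_0)$ as $x_0$ goes to infinity, so it leaves room for a singularity at spatial infinity. In Riemannian geometry such singularities do occur, even with positive curvature operator \cite{CRW}.

To carry (\ref{CZdecay}) from one point to all points, we study the growth of functions whose complex Hessian dominates {\it minus} the Ricci form. Our first result says that the three circle theorem of Liu \cite{Liu} holds for these functions up to an error of less than quadratic order.

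\begin{Theorem}\label{T1}
Let $M$ be a complete K\"ahler manifold of complex dimension $n$ with nonnegative bisectional curvature and with $|\nabla^jRm|\le A_j$ for all $j\ge0$. Let $0<\theta<\frac12$ and $K>1$. There is a constant $C$, depending only on $n,\theta,K$ and the $A_j$, with the following property. If $w\in C^2(M)$ satisfies
$$w_\ab+R_\ab\ge0,$$
then for every $x\in M$ the function $m(r)=\max_{\overline{B(x,r)}}w$ satisfies
$$
2m(Kr)\le m(r)+m(K^2r)+Cr^{2-\theta}\qquad\mbox{for all } r\ge C .
$$
\end{Theorem}

We say that $M$ has {\it no compact factor} if its universal cover does not split, isometrically and holomorphically, with a compact factor of positive dimension. This holds if $M$ is noncompact and its bisectional curvature is positive at one point. It also holds if $M$ is Stein. Our second result shows that Shi's assumption is then automatic.

\begin{Theorem}\label{T2}
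Let $M$ be a complete K\"ahler manifold of complex dimension $n$ with nonnegative bisectional curvature and no compact factor, and suppose $R\le\Lambda$ for some $\Lambda>0$. Then for every $0<\theta<\frac12$,
$$
k(x,r)\le \frac{C(n,\theta)\,\Lambda}{(1+\sqrt\Lambda\,r)^{\theta}}\qquad\mbox{for all } x\in M,\ r>0 .
$$
\end{Theorem}

The third result answers the long time existence problem.

\begin{Theorem}\label{T3}
Under the assumptions of Theorem \ref{T2}, the maximal solution of (\ref{flow}) has $T_{\max}=+\infty$. Moreover, for every $\varepsilon>0$,
$$
0\le R(x,t)\le C(n,\varepsilon)\,\Lambda\,(1+\Lambda t)^{2+\varepsilon}\qquad\mbox{on } M\times[0,+\infty).
$$
\end{Theorem}

Together with known results, this determines $T_{\max}$ in all cases. It also applies to noncollapsed metrics of unbounded curvature.

\medskip\noindent{\bf Corollary}\ {\it Let $M$ be a complete K\"ahler manifold with nonnegative bisectional curvature.

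(i) Suppose the curvature is bounded. Then $T_{\max}$ is finite if and only if $M$ has a compact factor. If $(N,\omega_N)$ is the maximal compact factor of the universal cover, then
$$T_{\max}=\sup\{t>0:\ [\omega_N]-2\pi t\,c_1(N)\mbox{ is a K\"ahler class}\}.$$

(ii) Suppose $M$ is noncompact, has no compact factor, and satisfies $\inf_x\Vol(B(x,1))>0$. Then (\ref{flow}) has a complete solution with nonnegative bisectional curvature on $[0,+\infty)$, whose curvature is bounded on every compact subinterval of $(0,+\infty)$.}

\medskip
The paper has five sections. Theorem \ref{T1} is proved in Section 2. Section 3 collects the estimate of Chen and Zhu and some facts on the heat equation. Theorem \ref{T2} is proved in Section 4, and Theorem \ref{T3} and the Corollary in Section 5.

Throughout, $g_\ab=g(\partial_\alpha,\partial_{\bar\beta})$, $\omega=\sqrt{-1}\,g_\ab\,dz^\alpha\wedge d\bar z^\beta$, $R=g^\ab R_\ab$ and $\Delta=g^\ab\partial_\alpha\partial_{\bar\beta}$. Thus $R$ and $\Delta$ are one half of their Riemannian counterparts. Nonnegative bisectional curvature implies $\Ric\ge0$ and $|Rm|\le C(n)R$.

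\section{The Three Circle Estimate}

As in \cite{Liu}, we compare $w$ with a radial function and examine the complex line tangent to a minimizing geodesic at a point of contact. For our functions this leaves an error, namely the Ricci curvature in the radial direction. We show that the error is small when the radial function is steep, by applying the maximum principle a second time, to the full Laplacian.

\begin{Lemma}\label{touch}
Let $M$ and $w$ be as in Theorem \ref{T1}, and let $x,y\in M$ with $d=d(x,y)\ge2$. Let $\chi$ be a $C^2$ function near $d$ with $\chi'(d)>0$ and $\chi''(d)\le0$. Suppose $w-\chi(d(x,\cdot))$ has a local maximum at $y$. Then for every integer $l\ge1$,
$$
-\chi''(d)-\frac{\chi'(d)}{d}\le C\Big(\frac1{\chi'(d)}+\frac1d\Big)^{\frac l{l+1}},
$$
where $C$ depends only on $n,l,A_0$ and $A_l$.
\end{Lemma}

\pf{Proof} In real terms, the hypothesis on $w$ reads
\begin{equation}\label{real}
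\nabla^2w(e,e)+\nabla^2w(Je,Je)\ge-2\Ric(e,e)
\end{equation}
for all tangent vectors $e$. Let $\gamma$ be a unit speed geodesic with $\gamma(0)=x$ and $\gamma(d)=y$, and put
$$q(s)=\Ric(\gamma'(s),\gamma'(s))\ge0 .$$
Since $d(x,\gamma(s))\le s$ and $\chi$ is increasing near $d$, the function $w(\gamma(s))-\chi(s)$ has a local maximum at $s=d$. Hence, at $y$,
\begin{equation}\label{radial}
\nabla^2w(\gamma',\gamma')\le\chi''(d).
\end{equation}

Let $E$ be a parallel unit vector field along $\gamma$, orthogonal to $\gamma'$. The curve $s\mapsto\exp_{\gamma(s)}(\tau\frac sdE(s))$, $0\le s\le d$, joins $x$ to $\exp_y(\tau E(d))$. Its length $L(\tau)$ satisfies
$$
L(0)=d,\qquad L'(0)=0,\qquad L''(0)=\frac1d-\int_0^d\frac{s^2}{d^2}\sec(\gamma',E)\,ds .
$$
The function $w(\exp_y(\tau E(d)))-\chi(L(\tau))$ has a local maximum at $\tau=0$. So at $y$ we have
\begin{equation}\label{normal}
\nabla^2w(E,E)\le\chi'(d)\Big(\frac1d-\int_0^d\frac{s^2}{d^2}\sec(\gamma',E)\,ds\Big).
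\end{equation}
Both (\ref{radial}) and (\ref{normal}) hold even if $y$ is a cut point of $x$.

First take $E=J\gamma'$. The holomorphic sectional curvature is nonnegative, so (\ref{real})--(\ref{normal}) give
\begin{equation}\label{first}
-\chi''(d)-\frac{\chi'(d)}d\le2q(d).
\end{equation}
Next sum (\ref{normal}) over an orthonormal basis of the normal space, add (\ref{radial}), and use the trace of (\ref{real}). As $\chi''(d)\le0$, we get
$$
-2R(y)\le\chi'(d)\Big(\frac{2n-1}d-\int_0^d\frac{s^2}{d^2}\,q(s)\,ds\Big).
$$
Set $\xi=1/\chi'(d)+1/d$. Since $q\ge0$, and $s/d\ge\frac12$ on $[d-1,d]$, it follows that
\begin{equation}\label{second}
\int_{d-1}^dq(s)\,ds\le C\xi .
\end{equation}

We also have $|q^{(l)}|\le C(n)A_l$. Compare $q$ with its Taylor polynomial of degree $l-1$ at $d$, and use the equivalence of norms on polynomials of that degree. For $0<h\le1$ this gives
$$
q(d)\le C(l)\Big(\frac1h\int_{d-h}^dq(s)\,ds+h^l\sup|q^{(l)}|\Big)\le C\Big(\frac\xi h+h^l\Big),
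$$
by (\ref{second}). If $\xi\le1$, the choice $h=\xi^{1/(l+1)}$ yields $q(d)\le C\xi^{l/(l+1)}$. If $\xi>1$, the same bound follows from $q\le C(n)A_0$. The lemma now follows from (\ref{first}). \eop

\pf{Proof of Theorem \ref{T1}} Since $\theta<\frac12$, we can fix $l$ so that
\begin{equation}\label{lchoice}
(1-\theta)\frac l{l+1}>\theta .
\end{equation}
Let $r\ge2$. For $r\le s\le K^2r$ define
$$
\chi(s)=m(r)+\frac{m(K^2r)-m(r)}{2\log K}\log\frac sr+r^{1-\theta}\Big(2K^2r\log\frac sr-(s-r)\Big).
$$
Because $m(K^2r)\ge m(r)$, on this interval we have
$$
\chi'\ge r^{1-\theta},\qquad\chi''<0,\qquad-\chi''-\frac{\chi'}s=\frac{r^{1-\theta}}s\ge K^{-2}r^{-\theta}.
$$
Moreover $\chi(r)=m(r)$ and $\chi(K^2r)\ge m(K^2r)$.

Suppose that $w-\chi(d(x,\cdot))$ is positive somewhere on the compact set $\{r\le d(x,\cdot)\le K^2r\}$. Its maximum on that set is then attained at a point $y$ with $r<d(x,y)<K^2r$, and Lemma \ref{touch} gives
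$$
K^{-2}r^{-\theta}\le C\big(2r^{\theta-1}\big)^{\frac l{l+1}} .
$$
By (\ref{lchoice}), this fails once $r$ exceeds a constant depending only on $n,\theta,K,A_0,A_l$. For such $r$ we conclude that $w\le\chi(d(x,\cdot))$ on the whole set. As $\chi$ is increasing,
$$
m(Kr)\le\chi(Kr)\le\frac{m(r)+m(K^2r)}2+2K^2(\log K)\,r^{2-\theta}.
$$
This proves the theorem. \eop

\section{The Heat Equation and Preliminary Estimates}

We need (\ref{CZdecay}) in the following form. It was proved by Chen and Zhu for positive bisectional curvature, and extended by Ni and Tam.

\begin{Lemma}[Chen-Zhu \cite{CZ}, Ni-Tam \cite{NT03}]\label{CZNT}
A simply connected complete K\"ahler manifold with nonnegative bisectional curvature splits isometrically and holomorphically as $N\times M'$, where either factor may be a point. The factor $N$ is compact. The factor $M'$ carries a smooth strictly plurisubharmonic function with bounded gradient, and it satisfies (\ref{CZdecay}) at each of its points.
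\end{Lemma}

Let us recall how the decay is obtained in \cite{CZ}. H\"ormander's estimate, with a multiple of the plurisubharmonic function as weight, gives a holomorphic $n$-form $\sigma$ with $\sigma(x_0)\ne0$ and $\log|\sigma|^2\le C(1+d(x_0,\cdot))$. One then integrates the Poincar\'e-Lelong inequality $\Delta\log|\sigma|^2\ge R$.

By Lemma \ref{CZNT}, $M$ has no compact factor exactly when its universal cover contains no compact complex submanifold of positive dimension. So this property is shared by all complete K\"ahler metrics of nonnegative bisectional curvature on $M$.

In the rest of this section we assume
$$
(*)\qquad
\begin{array}{l}
(M,g)\mbox{ is complete K\"ahler with nonnegative bisectional curvature,}\\
\mbox{and }|\nabla^jRm|\le A_j\mbox{ for all } j\ge0 .
\end{array}
$$
Let $P_t=e^{t\Delta}$ be the heat semigroup of the fixed metric $g$, with kernel $H(x,y,t)$. Set
$$
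S(x,t)=P_tR(x),\qquad w(x,t)=\int_0^tS(x,s)\,ds .
$$
Then $0\le w(x,t)\le t\sup R$, and
\begin{equation}\label{semigroup}
w(x,t+t')=w(x,t)+\int_MH(x,z,t)\,w(z,t')\,dV(z).
\end{equation}

Since $\Ric\ge0$, the results of Li and Yau \cite{LY} apply. In our normalization their Harnack inequality is
\begin{equation}\label{harnack}
S(y,s)\le\Big(\frac{s'}s\Big)^n\exp\Big(\frac{d(y,z)^2}{2(s'-s)}\Big)S(z,s'),\qquad0<s<s'.
\end{equation}
The kernel has total mass one. Its Gaussian upper and lower bounds, together with volume comparison, give
\begin{align}
\int_{B(x,\sqrt t/\delta)}H(x,z,t)\,dV(z)&\ge1-C(n)\delta\qquad(0<\delta<1),\label{tail}\\
S(x,t)&\le C(n)\sup_{r\ge\sqrt t}k(x,r),\label{upper}\\
k(x,r)&\le C(n)\,S(x,s)\qquad(r^2\le s\le2r^2).\label{lower}
\end{align}

The next lemma allows us to apply Theorem \ref{T1} to $w(\cdot,t)$. It is an instance of the heat deformation of nonnegative $(1,1)$-forms studied in \cite{NT03,Ni12}.

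\begin{Lemma}\label{psh}
Under $(*)$, we have $w_\ab(\cdot,t)+R_\ab\ge0$ for all $t\ge0$.
\end{Lemma}

\pf{Proof} The function $w$ solves $(\partial_t-\Delta)w=R$ with $w(\cdot,0)=0$. Pull this equation back by the exponential map to balls of a fixed small radius in the tangent spaces. By $(*)$ and the Schauder estimates, $w$ is smooth up to $t=0$ and has bounded Hessian on $M\times[0,T]$ for each $T$. So $h_\ab=w_\ab+R_\ab$ is bounded there, and $\partial_th_\ab=(\tr h)_\ab$. The form associated with $h$ is closed. Commuting derivatives in a unitary frame therefore gives
$$
\partial_th_\ab=\Delta h_\ab+R_{\alpha\bar\beta\gamma\bar\delta}h_{\delta\bar\gamma}-\frac12\big(R_{\alpha\bar\gamma}h_{\gamma\bar\beta}+h_{\alpha\bar\gamma}R_{\gamma\bar\beta}\big).
$$
If $h\ge0$, the zeroth order term is nonnegative on every null vector of $h$, because the bisectional curvature is nonnegative. Initially $h=\Ric\ge0$. The maximum principle for bounded solutions of this equation \cite{NT03} shows that $h\ge0$ for all time. \eop

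\section{Uniform Curvature Decay in Space}

We keep the notation of Section 3. Fix $0<\theta<\frac12$ and put
$$
a=1-\frac\theta2,\qquad W(x,t)=\frac{w(x,t)}{t^a}.
$$
Note that
\begin{equation}\label{trivial}
W(x,t)\le t^{\theta/2}\sup R .
\end{equation}

We first show that a large value of $W$ is never close to a local maximum. Near such a maximum, Theorem \ref{T1} would force $w(\cdot,t)$ to be almost constant. Then $w$ would grow almost linearly in $t$, which is faster than $t^a$.

\begin{Lemma}\label{step}
Assume $(*)$. There are constants $\delta=\delta(n,\theta)>0$ and $W_0>0$, the latter depending only on $n,\theta$ and the $A_j$, with the following property. If $W(x,t)\ge W_0$, then there exist $y\in M$ and $s>0$ with
$$
d(x,y)\le2\delta^{-4}\sqrt t,\qquad s\le3t,\qquad W(y,s)>(1+\delta)W(x,t).
$$
\end{Lemma}

\pf{Proof} Let $\delta$ be a small number, to be fixed at the end in terms of $n$ and $\theta$. Suppose the conclusion fails at $(x,t)$, and write $\mu=w(x,t)\ge W_0t^a$. Then
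\begin{equation}\label{almostmax}
w(y,s)\le(1+\delta)\,\mu\,(s/t)^a\quad\mbox{if } d(x,y)\le2\delta^{-4}\sqrt t\mbox{ and }0<s\le3t .
\end{equation}

Let $z\in B(x,\sqrt t/\delta)$. By Lemma \ref{psh} we may apply Theorem \ref{T1} to $w(\cdot,t)$ with center $z$ and with
$$r=\delta^2\sqrt t,\qquad K=\delta^{-3}.$$
Let $C$ be the constant of that theorem. If $W_0$ is large enough in terms of $\delta$, then $r\ge C$ by (\ref{trivial}), and
$$Cr^{2-\theta}\le Ct^a\le C\mu/W_0\le\delta\mu .$$
The ball $B(z,Kr)$ contains $x$, so $m(Kr)\ge\mu$. By (\ref{almostmax}), $m(K^2r)\le(1+\delta)\mu$. Theorem \ref{T1} thus gives $m(r)\ge(1-2\delta)\mu$. In other words, there is a point $z'$ with
$$
d(z,z')\le\delta^2\sqrt t,\qquad w(z',t)\ge(1-2\delta)\mu .
$$
Since $a>\frac12$, (\ref{almostmax}) also gives $w(z',\delta t)\le2\sqrt\delta\,\mu$. Therefore
$$
\int_{\delta t}^tS(z',s)\,ds\ge(1-4\sqrt\delta)\mu .
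$$

For $\delta t\le s\le t$, the Harnack inequality (\ref{harnack}) yields
$$
S(z',s)\le(1+\delta)^ne^{\delta^2/2}\,S(z,s+\delta^2t).
$$
Integrating in $s$, we obtain
$$
w\big(z,(1+\delta^2)t\big)\ge\big(1-C(n)\sqrt\delta\big)\mu\qquad\mbox{for every } z\in B(x,\sqrt t/\delta).
$$
Insert this in (\ref{semigroup}), and use (\ref{tail}) and $w\ge0$. The result is
$$
w\big(x,(2+\delta^2)t\big)\ge\big(2-C(n)\sqrt\delta\big)\mu .
$$
Comparing with (\ref{almostmax}), we find
$$
2-C(n)\sqrt\delta\le(1+\delta)(2+\delta^2)^a .
$$
Since $2^a<2$, this is false for a small enough $\delta=\delta(n,\theta)$. We fix such a $\delta$, and then fix $W_0$ as above. \eop

We now iterate Lemma \ref{step}, in the manner of the point selection arguments used for the Ricci flow \cite{Ham}. The values of $W$ grow exponentially in the number of steps, while the estimate of Chen and Zhu allows only polynomial growth. The uncontrolled constant in (\ref{CZdecay}) therefore does not enter the conclusion.

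\begin{Proposition}\label{main}
Assume $(*)$, and suppose that $M$ has no compact factor. With $W_0$ as in Lemma \ref{step},
$$
w(x,t)\le W_0\,t^{a}\qquad\mbox{for all } x\in M,\ t>0 .
$$
\end{Proposition}

\pf{Proof} Bounded solutions of the heat equation are determined by their initial values, so the function $w$ of the universal cover is the lift of that of $M$. We may thus assume that $M$ is simply connected. Suppose $W(x_0,t_0)>W_0$. By Lemma \ref{CZNT} there is a constant $C_0$ with
\begin{equation}\label{base}
k(x_0,r)\le C_0/r\qquad\mbox{for all } r>0 .
\end{equation}

We define $(x_j,t_j)$ inductively. Given $(x_j,t_j)$, let $x_{j+1}$ be the point $y$ provided by Lemma \ref{step}, and let $t_{j+1}$ maximize $W(x_{j+1},\cdot)$ on $(0,3t_j]$. The maximum is attained, by (\ref{trivial}). With $D=2\delta^{-4}$ we then have
$$
d(x_j,x_{j+1})\le D\sqrt{t_j},\qquad W(x_j,t_j)\ge(1+\delta)^jW_0 .
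$$
For $j\ge1$ the choice of $t_j$ implies $\partial_tW(x_j,t_j)\ge0$. Since $\partial_tw=S$, this means
\begin{equation}\label{big}
S(x_j,t_j)\ge\frac{a\,w(x_j,t_j)}{t_j}\ge a(1+\delta)^jW_0\,t_j^{-\theta/2}.
\end{equation}

By (\ref{trivial}), $t_j\to+\infty$. So there are infinitely many $j\ge1$ with $t_j\ge\max\{1,t_0,\dots,t_{j-1}\}$. For such $j$ we have $d(x_0,x_j)\le jD\sqrt{t_j}$. Hence, for $r\ge\sqrt{t_j}$,
$$
B(x_j,r)\subset B(x_0,2jDr)\subset B(x_j,3jDr).
$$
Volume comparison and (\ref{base}) give
$$
k(x_j,r)\le(3jD)^{2n}\,k(x_0,2jDr)\le(3jD)^{2n}\,C_0/r .
$$
By (\ref{upper}) it follows that $S(x_j,t_j)\le C_1j^{2n}t_j^{-1/2}$, with $C_1$ independent of $j$. Together with (\ref{big}), this shows that
$$
a(1+\delta)^jW_0\le C_1j^{2n}\,t_j^{(\theta-1)/2}\le C_1j^{2n}
$$
for infinitely many $j$, which is impossible. \eop

\pf{Proof of Theorem \ref{T2}} By scaling we may take $\Lambda=1$. We use the flow (\ref{flow}) for a short time to arrange $(*)$. By Shi's estimates \cite{Shi89} there is $\tau=\tau(n)>0$ such that $2\tau<T_{\max}$ and
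\begin{equation}\label{shi}
|\nabla^jRm|(x,t)\le C(n,j)\,t^{-j/2}\qquad\mbox{on } M\times(0,2\tau].
\end{equation}
The metric $\hat g=g(\cdot,\tau)$ satisfies $(*)$ with constants $A_j$ depending only on $n$ and $j$. It has no compact factor, by the observation after Lemma \ref{CZNT}. We mark its quantities with a hat. Proposition \ref{main} gives
\begin{equation}\label{what}
\hat w(x,t)\le W_0t^a,\qquad W_0=W_0(n,\theta).
\end{equation}
Integrating (\ref{lower}) over $r^2\le s\le2r^2$, we get
\begin{equation}\label{khat}
\hat k(x,r)\le C(n)\,r^{-2}\,\hat w(x,2r^2)\le C(n,\theta)\,r^{-\theta}.
\end{equation}

It remains to return to $g$. We have $C(n)^{-1}g\le\hat g\le g$. By (\ref{shi}), the function
$$f_0=\log\frac{\det g_\ab}{\det\hat g_\ab}=\int_0^\tau R(\cdot,t)\,dt$$
satisfies $|\nabla f_0|_g\le C(n)$. Take the trace of $\hat R_\ab=R_\ab+(f_0)_\ab$ with respect to $g$. Since $\hat R_\ab\ge0$ and $\hat g\le g$, we find
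$$R\le\hat R-\Delta f_0 .$$
Let $r\ge1$, and let $0\le\varphi\le1$ be a Lipschitz function which equals $1$ on $B(x,r)$, vanishes outside $B(x,2r)$, and has $|\nabla\varphi|\le1/r$. Multiplying by $\varphi$ and integrating by parts gives
$$
\int_{B(x,r)}R\,dV\le C\int_{\hat B(x,2r)}\hat R\,d\hat V+\frac Cr\Vol(B(x,2r)).
$$
The $\hat g$-volume of $\hat B(x,2r)$ is at most $\Vol(B(x,Cr))$. So (\ref{khat}) and volume comparison yield $k(x,r)\le C(n,\theta)r^{-\theta}$ for $r\ge1$. For $r\le1$ we have $k(x,r)\le1$, and the theorem follows. \eop

\noindent{\bf Remark 4.3}\ It is not enough to assume $R\le\Lambda$ on a fixed multiple of the ball in question. On Cao's steady soliton on $\mathbb C^n$, $n\ge2$, the scalar curvature is asymptotic to a constant times $1/d(O,\cdot)$ \cite{Cao96}. After rescaling at a distant point, $R$ is close to $1$ on an arbitrarily large ball. The large curvature is found far outside that ball, near the origin. This is why the proof must be allowed to move the center many times.

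\section{Curvature Growth in Time}

The passage from uniform decay in space to long time existence goes back to Shi \cite{Shi97}; see also \cite{CZ,NT04}. We give a short version based on (\ref{what}), which shows how the constants depend on the data.

\begin{Lemma}\label{volume}
Assume $(*)$, and suppose $w(x,t)\le W_0t^a$ for all $x$ and $t$, where $0<a<1$. Along the maximal solution of (\ref{flow}) set
$$
f(x,t)=\log\frac{\det g_\ab(x,0)}{\det g_\ab(x,t)}=\int_0^tR(x,t')\,dt' .
$$
Then $0\le f(x,t)\le C(a,W_0)(1+t)^{a/(1-a)}$ on $M\times[0,T_{\max})$.
\end{Lemma}

\pf{Proof} Here $\Delta$ and $P_s$ refer to the initial metric. Taking the trace of $R_\ab(\cdot,t)=R_\ab(\cdot,0)+f_\ab$ gives
$$
g^\ab(\cdot,0)R_\ab(\cdot,t)=R(\cdot,0)+\Delta f .
$$
The eigenvalues of $g(\cdot,t)$ with respect to $g(\cdot,0)$ lie in $(0,1]$, so their product $e^{-f}$ is at most each of them. Since $R_\ab(\cdot,t)\ge0$, the left side above is at least $e^{-f}R(\cdot,t)$. Thus, as in \cite[(4.3)]{CZ},
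\begin{equation}\label{ineq}
0\le\frac\partial{\partial t}\big(1-e^{-f}\big)\le R(\cdot,0)+\Delta f .
\end{equation}

Fix $0<t<T_{\max}$. On $M\times[0,t]$ both $f$ and $\Delta f$ are bounded, and $f$ is nondecreasing in time. Put
$$
F=\sup_Mf(\cdot,t),\qquad\sigma=2t(1+F),\qquad b=W_0\sigma^a,\qquad Q=\frac1\sigma\int_0^\sigma P_s\,ds .
$$
For $t'\le t$ and $s>0$ we have
\begin{equation}\label{duhamel}
\int_0^sP_{s'}\big(R(\cdot,0)+\Delta f(\cdot,t')\big)\,ds'=w(\cdot,s)+P_sf(\cdot,t')-f(\cdot,t').
\end{equation}
The left side is nonnegative by (\ref{ineq}). Taking $t'=t$ and averaging over $0\le s\le\sigma$, we get
$$
f(\cdot,t)\le b+Qf(\cdot,t).
$$
Next apply $Q$ to (\ref{ineq}), integrate over $[0,t]$, and use (\ref{duhamel}) with $s=\sigma$. This gives
$$
Q\big(1-e^{-f(\cdot,t)}\big)\le\frac t\sigma(b+F).
$$
Finally $f\le(1+F)(1-e^{-f})$, because $1-e^{-f}\ge f/(1+f)$. The last three inequalities imply
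$$
F\le b+(1+F)\frac t\sigma(b+F)=b+\frac{b+F}2 .
$$
Hence $F\le3b=3W_0\big(2t(1+F)\big)^a$. So either $F\le1$ or $F^{1-a}\le3W_0(4t)^a$, and the lemma follows. \eop

\pf{Proof of Theorem \ref{T3}} Take $\Lambda=1$, $\theta=2/(4+\varepsilon)$ and $a=1-\theta/2$, so that $a/(1-a)=3+\varepsilon$. By (\ref{shi}) the asserted bound holds on $[0,2\tau]$. We restart the flow at time $\tau$. From now on $g(t)$, $0\le t<T$, denotes the maximal solution with $g(0)=\hat g$. By (\ref{what}) and Lemma \ref{volume},
\begin{equation}\label{fbound}
f(x,t)\le C(n,\varepsilon)(1+t)^{3+\varepsilon}\qquad\mbox{on } M\times[0,T).
\end{equation}

Suppose $T<+\infty$. Since $e^{-f}\hat g\le g(t)\le\hat g$, the metrics $g(t)$ are uniformly equivalent to $\hat g$ on $[0,T)$. Let $\Psi$ be the difference of the connections of $g(t)$ and $\hat g$, and let $\Delta_t$ be the Laplacian of $g(t)$. The curvature of $\hat g$ and its derivative are bounded. Therefore the standard second order, third order and curvature computations (see \cite{SW}) give
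\begin{align*}
(\partial_t-\Delta_t)\tr_{\hat g}g(t)&\le C-C^{-1}|\Psi|^2,\\
(\partial_t-\Delta_t)|\Psi|^2&\le C(1+|\Psi|^2)-C^{-1}|Rm|^2,\\
(\partial_t-\Delta_t)(1+|Rm|^2)^{1/2}&\le C|Rm|^2,
\end{align*}
with $C$ uniform on $M\times[0,T)$. All three functions are bounded on $M\times[0,T']$ for each $T'<T$, so the maximum principle applies. Let $B$ be a large constant. Applied to $|\Psi|^2+B\tr_{\hat g}g(t)$, it bounds $|\Psi|$ on $M\times[0,T)$. Applied next to $(1+|Rm|^2)^{1/2}+B|\Psi|^2$, it bounds $|Rm|$ there. This contradicts the maximality of $T$. Hence $T=+\infty$.

By the Harnack inequality of Cao \cite{Cao92} for complete solutions with bounded nonnegative bisectional curvature, $tR(x,t)$ is nondecreasing in $t$. Consequently
$$
(\log2)\,t\,R(x,t)\le\int_t^{2t}R(x,s)\,ds\le f(x,2t).
$$
With (\ref{fbound}) this gives $R(x,t)\le C(n,\varepsilon)(1+t)^{2+\varepsilon}$ for $t\ge\tau$. In the original time variable this covers $[2\tau,+\infty)$, and the proof is complete. \eop

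\pf{Proof of the Corollary} (i) Write the universal cover as $N\times M'$, as in Lemma \ref{CZNT}. If $N$ is a point, Theorem \ref{T3} applies to $M$. Suppose that $N$ has dimension $p\ge1$. By Theorem \ref{T3}, the flow on $M'$ has bounded curvature on every finite time interval. By Tian and Zhang \cite{TZ}, the maximal existence time $T_N$ of the flow on $N$ is the supremum in the statement. Being compact and simply connected, $N$ is not flat. Hence its total scalar curvature is positive, that is, $c_1(N)\cdot[\omega_N]^{p-1}>0$, and so $T_N<+\infty$. Complete solutions of bounded curvature are unique \cite{CZ06}, so the lift of the flow on $M$ is the product of the flows on $N$ and $M'$. Therefore $T_{\max}=T_N$.

(ii) Under these assumptions Lee and Tam \cite{LT} constructed a complete solution on some interval $[0,t_0]$, with nonnegative bisectional curvature and $|Rm|\le C/t$. The metric $g(\cdot,t_0/2)$ has bounded curvature and no compact factor. Theorem \ref{T3} gives a solution starting from it for all later times. By \cite{CZ06}, the two solutions agree on $[t_0/2,t_0]$. \eop

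\noindent{\bf Remark 5.2}\ We do not claim that the exponents in Theorems \ref{T2} and \ref{T3} are optimal. Cao's steady soliton \cite{Cao96} shows that $\theta$ cannot exceed $1$, and that $\sup_MR(\cdot,t)$ need not decay. If (\ref{what}) held with $a=\frac12$, which corresponds to $\theta=1$, the argument of this section would give $R\le C(n)\Lambda$ for all time. We leave this endpoint open.

\end{document}
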